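\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\mce}{\mathscr E}
\newcommand{\mca}{\mathscr A}
\newcommand{\mcb}{\mathscr B}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\id}{\operatorname{Id}}
\newcommand{\p}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\eps}{\epsilon}
\newcommand{\wt}{\widetilde}

\begin{document}
\title{Nonlinear elastic waves and an inverse problem with local data}
\author{Claude}
\date{Autonomous unpublished manuscript}

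\begin{abstract}
We study the wave equation of a hyperelastic body whose linearization is isotropic. The displacement-to-traction map is measured for time $T$ on an arbitrary open piece of the boundary. We prove that it determines the density and the whole Taylor series of the stored energy at every point whose shear travel time from that piece is less than $T/2$. For the five constant model this gives all six parameters from the first two linearizations. No convexity, non-trapping or non-degeneracy condition is imposed, and the inaccessible part of the boundary need not be known.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{The nonlinear elastic model}
By an elastic {\em body} we mean a triple $(\Omega,\rho,\mce)$. Here $\Omega\subset\R^3$ is a bounded connected open set with smooth boundary, $\rho\in C^\infty(\overline\Omega)$ is the density, and $\mce(x,e)$ is the stored energy. A displacement $u$ with gradient $H=\nabla u=(\p u_i/\p x_j)$ produces the strain
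\[
e=\sym H+\tfrac12H^TH,\qquad \sym H=\tfrac12(H+H^T).
\]
The energy is smooth for $x\in\overline\Omega$ and small symmetric $e$. Its Taylor series in $e$ is
\begin{equation}\label{eqenergy}
\mce\sim\mce_2+\mce_3+\cdots,\qquad \mce_2=\tfrac12\la(x)(\tr e)^2+\mu(x)\tr(e^2),
\end{equation}
with $\mce_k$ homogeneous of degree $k$. Our standing assumption is
\begin{equation}\label{eqassum}
\rho>0,\qquad \mu>0,\qquad \la+\mu>0\qquad\text{on }\overline\Omega.
\end{equation}
The terms $\mce_k$, $k\ge3$, are arbitrary. They may vanish or be anisotropic. The main example is the five constant model \cite{Gol,LL} with variable coefficients, in which
\begin{equation}\label{eqfive}
\mce_3=\tfrac13A(x)\tr(e^3)+B(x)\tr(e^2)\tr e+\tfrac13C(x)(\tr e)^3 .
\end{equation}

Let $W(x,H)$ denote the energy as a function of $H$. The stress is
\[
S(x,H)=\frac{\p W}{\p H}=\sigma(H)+R(x,H),\qquad \sigma(H)=\la(\tr H)\id+2\mu\sym H,
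\]
where $R=O(|H|^2)$. The linearized operator $Pu=\rho\,\p_t^2u-\nabla\cdot\sigma(\nabla u)$ has the wave speeds
\[
c_P=\sqrt{(\la+2\mu)/\rho}\ >\ c_S=\sqrt{\mu/\rho},
\]
and we put $g_{P/S}=c_{P/S}^{-2}dx^2$.

\subsection{The nonlinear responses}
Let $\Gamma\subset\p\Omega$ be open and non-empty, and let $T>0$. For $f\in C_0^\infty((0,\infty)\times\Gamma)$, consider
\begin{equation}\label{eqnon}
\begin{gathered}
\rho\,\p_t^2u-\nabla\cdot S(x,\nabla u)=0\ \text{ in }(-\infty,T)\times\Omega,\\
u=f\ \text{ on }(-\infty,T)\times\p\Omega,\qquad u=0\ \text{ for }t<0.
\end{gathered}
\end{equation}
For small $f$ there is a unique small solution, bounded in any prescribed Sobolev norm by a norm of $f$. This is \cite[Theorem 2.1]{DUW}, whose proof rests on \cite{DH} and does not use the special form \eqref{eqfive}. With $\nu$ the exterior normal, the local displacement-to-traction map is
\[
\La_{T,\Gamma}(f)=S(x,\nabla u)\nu|_{(0,T)\times\Gamma}.
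\]
It has an asymptotic expansion
\begin{equation}\label{eqexp}
\La_{T,\Gamma}(\eps f)\sim\eps\La^{(1)}(f)+\eps^2\La^{(2)}(f)+\cdots,\qquad\eps\to0 .
\end{equation}
The response $\La^{(k)}$ records the interaction of $k$ waves. It is computed from linear problems that involve only $\rho$ and $\mce_2,\dots,\mce_{k+1}$, see Section \ref{sec-resp}. These responses are all that we use.

\subsection{The inverse problem}
For $x\in\Omega$, let $d_{P/S}(x,\Gamma)$ be the infimum of the $g_{P/S}$-lengths of paths from $\Gamma$ to $x$ that lie in $\Omega$ apart from their initial point. Set
\[
\Omega_T=\{x\in\Omega:\ 2d_S(x,\Gamma)<T\}.
\]

\begin{theorem}\label{main}
In the five constant model, for any $\Gamma$ and $T$ as above, $\La_{T,\Gamma}$ determines $\rho,\la,\mu,A,B,C$ on $\overline{\Omega_T}$. In particular, it determines them on $\overline\Omega$ if $T>2\sup_{x\in\Omega}d_S(x,\Gamma)$. Only $\La^{(1)}$ and $\La^{(2)}$ are needed.
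\end{theorem}

Since $\La^{(1)},\La^{(2)}$ see $S$ only up to quadratic terms, the theorem also covers the truncated stress tensors used in \cite{DUW,UZ3}. It follows from the case $m=2$ of the next result. A tilde always marks the objects that belong to a second body.

\begin{theorem}\label{main2}
Let $(\Omega,\rho,\mce)$ and $(\wt\Omega,\wt\rho,\wt\mce)$ be bodies satisfying \eqref{eqenergy} and \eqref{eqassum}. Suppose that $\Omega\cap O=\wt\Omega\cap O$ for an open set $O\subset\R^3$, and that $\Gamma=\p\Omega\cap O$ is not empty. Let $T>0$ and $m\ge2$. If $\La^{(k)}=\wt\La^{(k)}$ for $1\le k\le m$, then $\Omega_T=\wt\Omega_T$, and on this set
\[
\rho=\wt\rho,\qquad \mce_k=\wt\mce_k\quad\text{for }2\le k\le m+1 .
\]
If moreover $T>2\sup_{x\in\Omega}d_S(x,\Gamma)$, then $\Omega=\wt\Omega$.
\end{theorem}

Thus $\La_{T,\Gamma}$ determines the whole Taylor series of $\mce$ over $\Omega_T$. The factor $2$ in the definition of $\Omega_T$ cannot be lowered, because no $\La^{(k)}$ sees the region $2d_P>T$, see Remark \ref{rmsharp}. We do not decide what can be recovered in the intermediate region $2d_P<T<2d_S$ of a given body.

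This inverse problem was introduced by de Hoop, Uhlmann and Wang \cite{DUW}. They determined $\la,\mu,A,B$ when $\rho=1$, $\Gamma=\p\Omega$, the boundary is strictly convex, there are no conjugate points, and $T$ exceeds twice the shear diameter. Uhlmann and Zhai \cite{UZ1,UZ2} obtained all six parameters under a simplicity or convex foliation condition. Their recent paper \cite{UZ3} is the closest to ours. It assumes data on the whole boundary, non-trapping wave speeds, a convex boundary and $\la+3\mu+A+2B\ne0$. It recovers $\rho,\la,\mu,A,B$ everywhere and $C$ on the closure of $\{\nabla(\mu^2/\rho)\ne0\}$. Theorem \ref{main} removes each of these restrictions.

For the linear system, uniqueness under geometric conditions is proved in \cite{Ra,HU,SUV,Zh}, and \cite{SUV} allows local data. The static problem with full data was recently solved in \cite{OAI} and \cite{DD}. Diao, Dong, Durdiev and Zhou \cite{DDDZ} then showed that $\La^{(1)}$ determines $\rho,\la,\mu$ without geometric conditions if $\Gamma=\p\Omega$, $3\la+2\mu>0$, and $T>2\sup d_S$ for both candidate bodies. In that setting our contribution is the recovery of $\mce_k$, $k\geq3$. For small $\Gamma$ or short $T$ the recovery of $\rho,\la,\mu$ without geometric conditions also appears to be new. It uses $\La^{(2)}$, so it does not settle the linear problem with local data.

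The proof enlarges the known region in small steps, so that rays are followed only over short distances. First, the nonlinear responses are moved through the known region with no loss of time beyond the shear travel time. The use of Runge approximation to move linear data goes back to \cite{KV}, and \cite{CNO} moves linear elastodynamic data across known subdomains. Second, the wave speeds and the density just outside the known region are found from a P--S interaction which no choice of $\mce_3$ can suppress. The recovery of geometry from wave interactions originates in \cite{KLU} and was applied to elastic wave speeds in \cite{UZ3}. Reading $\rho$ from the interaction amplitude is an idea of \cite{UZ2}. Third, the terms $\mce_k$, $k\ge3$, are found from the non-oscillating wave which a packet generates together with its complex conjugate. This effect is known as rectification, see \cite{SBS} for a scalar equation. It detects $C$, which is absent from the leading singularities studied in \cite{DUW}.

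\section{The responses to small data}\label{sec-resp}
By \eqref{eqassum} the spatial part of $P$ is strongly elliptic, and we use the following standard facts. If $F$ and $f$ are smooth and vanish for $t\ll0$, the problem $Pu=F$, $u|_{\R\times\p\Omega}=f$ has a unique solution vanishing for $t\ll0$. It is smooth on $\R\times\overline\Omega$, and on bounded time intervals each $C^k$ norm of $u$ is bounded by some $C^{k'}$ norm of the data. For $f=0$ and $F\in L^2$ there is a unique solution of finite energy. Supports spread with speed at most $c_P$, as one sees from the energy density $\rho|\p_tu|^2+\mu|\nabla u|^2+(\la+\mu)|\nabla\cdot u|^2+|u|^2$.

For $f=0$ we write $u=Q^+F$, and $Q^-F$ is the solution that vanishes for $t\gg0$. These operators commute with time translations, are interchanged by time reversal, and satisfy
\begin{equation}\label{eqrec}
\langle Q^+F,G\rangle=\langle F,Q^-G\rangle .
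\end{equation}
All pairings and multilinear forms are extended complex linearly, and $H:H'=\sum H_{ij}H'_{ij}$.

Given formal series $F=\sum_{k\ge1}\eps^kF_k$ and $f=\sum_{k\ge1}\eps^kf_k$, the equation $Pu=F+\nabla\cdot R(x,\nabla u)$ with boundary value $f$ has a unique {\em formal solution} $u=\sum_{k\ge1}\eps^ku_k$ vanishing for $t\ll0$. It is given by
\begin{equation}\label{eqhier}
Pu_k=F_k+\nabla\cdot R_k,\qquad u_k|_{\R\times\p\Omega}=f_k,
\end{equation}
where $R_k$ is the coefficient of $\eps^k$ in $R(x,\nabla u)$ and involves only $u_1,\dots,u_{k-1}$. For zero source and boundary value $\eps f$, the coefficient of $\eps^k$ in the traction on $(0,T)\times\Gamma$ is $\La^{(k)}(f)$. Applying the linear estimates to the difference between the true solution and the partial sums gives \eqref{eqexp}. For the source $\eps F$ and zero boundary value we write $u_k=Q^{(k)}(F)$, so $Q^{(1)}=Q^+$. The maps $\La^{(k)}$ and $Q^{(k)}$ are homogeneous polynomials of degree $k$, and their polarizations give the response to any formal series.

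Let $N_k(x)$ be the $k$-th derivative of $W(x,\cdot)$ at $0$, a symmetric $k$-linear form on matrices. For $m\ge2$,
\begin{equation}\label{eqRm}
R_m:H=\frac1{m!}N_{m+1}(H,\nabla u_1,\dots,\nabla u_1)+R_m':H,
\end{equation}
where $R_2'=0$ and $R_m'$ is built from $N_3,\dots,N_m$ and $u_1,\dots,u_{m-1}$. Let $u_0$ solve $Pu_0=0$ and vanish for $t\gg0$, with boundary value $f_0$ supported in $(-\infty,T)\times\Gamma$. Green's formula and \eqref{eqhier} give, for $m\ge2$,
\begin{equation}\label{eqgreen}
\langle\La^{(m)}(f),f_0\rangle=\iint R_m:\nabla u_0\,dxdt,\qquad
\langle Q^{(m)}(F),F_0\rangle=-\iint R_m:\nabla Q^-F_0\,dxdt .
\end{equation}

\begin{definition}
Two bodies {\em agree to order $k$} in a set $U\subset\Omega\cap\wt\Omega$ if $\rho=\wt\rho$ and $\mce_j=\wt\mce_j$, $2\le j\le k$, in $U$. For open $Y\subset\Omega\cap\wt\Omega$, they are {\em $m$-equivalent on $(Y,\ell)$} if
\[
Q^{(k)}(F)=\wt Q^{(k)}(F)\ \text{ in }(0,\ell)\times Y\qquad\text{for all }F\in C_0^\infty((0,\infty)\times Y),\ 1\le k\le m .
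\]
\end{definition}

The condition is empty if $m=0$ or $\ell\le0$. By time translation it applies to any window of length $\ell$. Boundary measurements are converted to this form by attaching a small cap to both bodies.

\begin{lemma}\label{lmext}
Let $m\ge1$ and $z\in\Gamma$. Suppose that $\La^{(k)}=\wt\La^{(k)}$ for $k\le m$, and that $\rho-\wt\rho$ and $\mce_k-\wt\mce_k$, $k\le m+1$, vanish to infinite order on a neighborhood of $z$ in $\Gamma$. Then the same open cap $E$ can be attached to both bodies so that $z$ is an interior point of the enlarged domains $\Omega^e,\wt\Omega^e$, and the enlarged bodies agree to order $m+1$ in $E$ and are $m$-equivalent on $(E,T)$.
\end{lemma}

\begin{proof}
Take a small $b\in C_0^\infty(\Gamma)$ supported in that neighborhood, with $b\ge0$ and $b(z)>0$. Put $E=\{y+r\nu(y):0<r<b(y)\}$ and $\Omega^e=\Omega\cup\{b>0\}\cup E$, and define $\wt\Omega^e$ likewise. Extend $\rho,\mce_2,\dots,\mce_{m+1}$ smoothly to $E$. The same functions extend the second body smoothly, and \eqref{eqassum} persists for small $b$. The higher terms play no role.

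Let $v$ be the formal solution in $\Omega^e$ with source $\eps F$ supported in $(0,\infty)\times E$. Its trace on $\p\Omega$ is supported in $(0,\infty)\times\supp b$. Let $\wt u$ be the formal solution in $\wt\Omega$ with this boundary value. The tractions of $v$ and $\wt u$ agree on $(0,T)\times\Gamma$ modulo $\eps^{m+1}$. Consider the series equal to $v$ in $E$ and to $\wt u$ in $\wt\Omega$. By induction on $k\le m$, its $k$-th coefficient is a finite energy solution of \eqref{eqhier} in $\wt\Omega^e$ for $t<T$, and so equals $\wt Q^{(k)}(F)$.
\end{proof}

\section{Analysis of the linearized system}\label{sec-lin}
From now on, the length of a path means its $g_S$-length.

\subsection{Unique continuation and approximation}
We need the following result of Eller, Isakov, Nakamura and Tataru \cite[Theorem 5.5]{EINT}. Let the coefficients of $P$ be smooth and independent of time. If a smooth solution of $Pw=0$ vanishes on one side of a smooth hypersurface that is non-characteristic for both $\p_t^2-c_P^2\Delta$ and $\p_t^2-c_S^2\Delta$, then it vanishes near the hypersurface. This applies to $\{\phi=0\}$ whenever $|\p_t\phi|<c_S|\nabla\phi|$. We recall how the usual global form follows.

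\begin{lemma}\label{lmucp}
Let $Y\subset U\subset\Omega$ be open and $-\infty\le t_1<t_2\le\infty$. Let $w$ be a distribution with $Pw=0$ in $(t_1,t_2)\times U$ and $w=0$ in $(t_1,t_2)\times Y$. If $x$ is joined to $Y$ by a path in $U$ of length less than $a$, then $w=0$ near $(t_1+a,t_2-a)\times\{x\}$.
\end{lemma}

\begin{proof}
After mollification in $t$, elliptic regularity makes $w$ smooth, so we may assume that it is. Suppose that $w=0$ near $[t_0-s,t_0+s]\times\{y\}$, where $s$ is so small that the $g_S$-distance $r$ from $y$ is smooth on $\{0<r\le s\}\subset U$. Given $0<s'<s$, choose a smooth $h$ on $[-s,s]$, positive in the interior, with $h(\pm s)=0$, $h(0)=s'$ and $|h'|<1$. If $\supp w$ met $\{t=t_0,\ r\le s'\}$, then $r/h(t-t_0)$ would attain a minimum $\theta\in(0,1]$ on $\supp w\cap\{|t-t_0|<s,\ r\le s\}$. The local theorem for the surface $r=\theta h(t-t_0)$ excludes this. So the vanishing spreads over the distance $s'$ at the cost of time $s$ at each end. Now subdivide the path.
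\end{proof}

The next lemma approximates waves in both bodies with one sequence of sources.

\begin{lemma}\label{lmrunge}
Let the bodies agree to order $2$ in an open set $U_1\Subset\Omega\cap\wt\Omega$, and let $Y\subset U_1$ be open. Let $F\in C_0^\infty((a,\infty)\times U_1)$, and suppose that every point of the spatial projection of $\supp F$ is joined to $Y$ by a path in $U_1$ of length less than $a$. For each $\ell>0$ there are $G_j\in C_0^\infty((0,\infty)\times Y)$ such that
\[
Q^+G_j\to Q^+F\ \text{ in }C^\infty([0,\ell]\times(\overline\Omega\setminus\overline{U_1})),\qquad
\wt Q^+G_j\to\wt Q^+F\ \text{ in }C^\infty([0,\ell]\times(\overline{\wt\Omega}\setminus\overline{U_1})).
\]
\end{lemma}

\begin{proof}
Choose $\eta>0$ with $\supp F\subset\{t>a+\eta\}$. We first approximate in the product of the $L^2$ spaces of $(0,\ell+\eta)\times(\Omega\setminus\overline{U_1})$ and $(0,\ell+\eta)\times(\wt\Omega\setminus\overline{U_1})$. Let $(g,\wt g)$ in this space annihilate $(Q^+G,\wt Q^+G)$ for all $G\in C_0^\infty((\eta,\infty)\times Y)$. Extend $g,\wt g$ by zero. Then $w=Q^-g+\wt Q^-\wt g$ solves $Pw=0$ in $\R\times U_1$, and it vanishes in $(\eta,\infty)\times Y$ by \eqref{eqrec}. By Lemma \ref{lmucp} it vanishes on $\supp F$. So $(g,\wt g)$ annihilates $(Q^+F,\wt Q^+F)$, and the Hahn--Banach theorem gives the $L^2$ approximation.

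Now convolve all sources in $t$ with a fixed mollifier supported in $(-\eta,\eta)$. All time derivatives then converge in $L^2$ for $t\le\ell$. Outside $\overline{U_1}$ the waves satisfy $\nabla\cdot\sigma(\nabla v)=\rho\,\p_t^2v$ and the homogeneous Dirichlet condition. Elliptic estimates, in the interior and at the boundary, give convergence in $C^\infty$. Finally let the mollifier tend to the delta function and take a diagonal sequence.
\end{proof}

\subsection{Determination at the boundary}
The following is due to Rachele \cite{Ra0}. We include a proof that uses only local data and \eqref{eqassum}.

\begin{lemma}\label{lmbdy}
If $\La^{(1)}=\wt\La^{(1)}$, then $\rho-\wt\rho$, $\la-\wt\la$ and $\mu-\wt\mu$ vanish to infinite order on $\Gamma$.
\end{lemma}

\begin{proof}
Write $x=y-r\nu(y)$ near $y_0\in\Gamma$. Take a real function $\theta(y)$ whose tangential gradient $\xi$ is non-zero at $y_0$, and a small real $\omega$. We look for approximate solutions
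\[
u_\tau=e^{i\tau(\theta(y)+\omega t)}\sum_{j=0}^J\tau^{-j}U_j(t,y,\tau r),\qquad\tau\to\infty,
\]
cut off to small $r$, with $U_j(t,y,s)$ of Schwartz class in $s\ge0$. Expanding the coefficients in $r=s/\tau$ turns $\tau^{-2}P$ into a series $\sum\tau^{-j}L_j$ of differential operators with coefficients polynomial in $s$, where
\[
L_0U=-\rho\omega^2U-(\la+\mu)\mathcal D(\mathcal D\cdot U)-\mu(\mathcal D\cdot\mathcal D)U,\qquad\mathcal D=i\xi-\nu\p_s .
\]
For $|\omega|<c_S|\xi|$ this ordinary differential operator, whose coefficients do not depend on $s$, is coercive on $H_0^1(\R_+)$. Its Dirichlet problem is therefore uniquely solvable in the Schwartz class, smoothly in $(t,y)$. Take $\chi\in C_0^\infty((0,T)\times\Gamma)$ real and supported near $y_0$, and let $c$ be one of the speeds. Put
\[
U_0=\chi(t,y)e^{-\kappa s}a,\qquad\kappa=(|\xi|^2-\omega^2/c^2)^{1/2},\qquad\zeta=i\xi+\kappa\nu .
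\]
Then $L_0U_0=0$ if $c=c_P$ and $a=\zeta$, or if $c=c_S$ and $a$ is a unit vector orthogonal to $\xi$ and $\nu$. Solving for $U_1,\dots,U_J$ with $J$ large makes $Pu_\tau$ smaller than any given power of $\tau^{-1}$ in any given $C^k$ norm. Construct $\wt u_\tau$ in the same way for the second body, and let $w_\tau$ be its complex conjugate. Apply $\La^{(1)}-\wt\La^{(1)}=0$ to the trace of $u_\tau$ and pair with that of $w_\tau$. Green's formula gives
\[
\iint\big[(\sigma-\wt\sigma)(\nabla u_\tau):\nabla w_\tau-(\rho-\wt\rho)\p_tu_\tau\cdot\p_tw_\tau\big]dxdt=O(\tau^{-M}),
\]
with $M$ as large as we wish.

Suppose that the three differences are $O(r^j)$, $j\ge0$, and let $\rho_j,\la_j,\mu_j$ be their coefficients of $r^j$. Multiply by $\tau^{j-1}$, let $\tau\to\infty$, and then let $\chi$ concentrate at a point. For $c=c_S$ we get $\mu_j(|\xi|^2+\kappa\wt\kappa)=\rho_j\omega^2$. Taking $\omega=0$ and then $\omega\ne0$ shows that $\mu_j=\rho_j=0$. For $c=c_P$ we then get $\la_j\omega^4=0$, since $\zeta\cdot\zeta=-\omega^2/c_P^2$. Induction on $j$ proves the lemma.
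\end{proof}

\subsection{Wave packets}
Let $c$ be $c_P$ or $c_S$, and let $\varphi$ be a real solution of $c|\nabla\varphi|=1$ in an open subset of $\Omega$. The integral curves of $X=c^2\nabla\varphi$ are called rays. Fix a ray $\gamma:[-\delta,\delta]\to\Omega$ with $\varphi(\gamma(t))=t$. Let $\Pi$ be the orthogonal projection onto the span of $\nabla\varphi$ if $c=c_P$, and onto its orthogonal complement if $c=c_S$. The transport equation is
\begin{equation}\label{eqtrans}
\Pi a=a,\qquad\Pi\,(2X\cdot\nabla+\operatorname{div}X)(\rho^{1/2}a)=0 .
\end{equation}
It is a linear ordinary differential equation along each ray, so $a(\gamma(0))$ can be any vector in the range of $\Pi$. A solution may be multiplied by any function that is constant on rays.

\begin{lemma}\label{lmpacket}
Let $a$ solve \eqref{eqtrans} and be supported in a thin tube of rays around $\gamma$. Let $\chi\in C_0^\infty(\R)$ be supported near $0$, and let $\omega\neq0$. Let $\vartheta(t)$ increase smoothly from $0$ to $1$, with $\supp\vartheta'\subset(-\delta,-\delta/2)$. There are functions
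\[
u_\tau=e^{i\tau\omega(t-\varphi)}\Big(\chi(t-\varphi)a+\sum_{j=1}^J\tau^{-j}\alpha_j(t,x)\Big)
\]
supported where $x$ is in the tube and $t-\varphi\in\supp\chi$, such that $F_\tau=[P,\vartheta]u_\tau$ satisfies
\[
Q^+F_\tau=\vartheta u_\tau+O(\tau^{-2})\quad\text{in }C^1([-\delta,\delta]\times\overline\Omega).
\]
The source $F_\tau$ depends on $\rho,\la,\mu,\varphi,a$ only through their values near $\gamma([-\delta,-\delta/2])$. The same holds for $Q^-$, with $\vartheta(-t)$ and $\gamma([\delta/2,\delta])$.
\end{lemma}

\begin{proof}
Put $p=\nabla\varphi$. For a vector field $b(x)$ and a profile $h$,
\[
P\big(b\,h(t-\varphi)\big)=h''M_0b+h'M_1b+hM_2b,
\]
where
\[
M_0=(\rho-\mu|p|^2)\id-(\la+\mu)p\otimes p,\quad M_1b=\sigma(\nabla b)p+\nabla\cdot\sigma(b\otimes p),\quad M_2b=-\nabla\cdot\sigma(\nabla b).
\]
The matrix $M_0$ is symmetric and its kernel is the range of $\Pi$. If $\Pi b=b$, a direct computation using the symmetry of $\nabla p$ gives
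\[
\Pi M_1b=\Pi\big(2\rho X\cdot\nabla b+\operatorname{div}(\rho X)b\big).
\]
So \eqref{eqtrans} says that $M_0a=0$ and $\Pi M_1a=0$. Starting from $a_0=a$ and $a_{-1}=0$, we solve
\[
M_0a_j+M_1a_{j-1}+M_2a_{j-2}=0,\qquad j\ge1 .
\]
This equation fixes $(\id-\Pi)a_j$. The solvability condition for the next one is a transport equation for $\Pi a_j$, which we solve with zero data on $\{\varphi=-\delta/2\}$. Put
\[
u_\tau=\sum_{j=0}^Ja_jh^{(J-j)}(t-\varphi),\qquad h(s)=(i\tau\omega)^{-J}e^{i\tau\omega s}\chi(s).
\]
Only $h$ and $h'$ survive in $Pu_\tau$, so it is $O(\tau^{k+1-J})$ in $C^k$. Since $P(\vartheta u_\tau)=F_\tau+\vartheta Pu_\tau$, the claim follows for large $J$. The backward case is identical.
\end{proof}

\section{The nonlinear interaction}\label{sec-non}
This section proves the local step. Let $V\Subset\Omega\cap\wt\Omega$ be a ball centered at $x_0$. Let $\beta$ be a smooth real function with $\beta(x_0)=0$ and $|\nabla\beta(x_0)|=1$, and put
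\[
V_\pm=V\cap\{\pm\beta>0\},\qquad\Sigma=V\cap\{\beta=0\}.
\]
For sources $F_0,\dots,F_m$ we write $v_0=Q^-F_0$ and $v_k=Q^+F_k$, $k\ge1$.

\begin{prop}\label{proploc}
Let $m\ge2$. Assume that the bodies agree to order $2$ in $V_-$ and, if $m\ge3$, to order $m$ in $V_+$. Assume that
\begin{equation}\label{eqid}
\int_\R\int_{V_+}N_{m+1}(\nabla v_0,\dots,\nabla v_m)\,dxdt=\int_\R\int_{V_+}\wt N_{m+1}(\nabla\wt v_0,\dots,\nabla\wt v_m)\,dxdt
\end{equation}
for all $F_0,\dots,F_m\in C_0^\infty(\R\times V_-)$ supported in some fixed neighborhood of $(0,x_0)$. Then the bodies agree to order $m+1$ at all points of $V_+$ close to $x_0$.
\end{prop}

We call such sources {\em admissible}. We take $x_0=0$ and write $n_*=\nabla\beta(0)$. Sections \ref{sec-symbol}--\ref{sec-speed} deal with $m=2$ and determine $\rho,\la,\mu$. Section \ref{sec-self} finishes the proof for all $m$.

\subsection{The symbol of the P--S interaction}\label{sec-symbol}
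Fix a point $x$. For unit vectors $n_1\ne\pm n_2$, put $p_1=n_1/c_P$ and $p_2=n_2/c_S$. As $p_1$ lies inside the sphere $|p|=1/c_S$, the line through $p_1$ and $p_2$ meets this sphere at exactly one more point $p_0=n_0/c_S$. Write $p_1=\omega_0p_0+\omega_2p_2$ with $\omega_0,\omega_2>0$ and $\omega_0+\omega_2=1$, and set $\omega_1=-1$. We obtain the resonance conditions
\begin{equation}\label{eqres}
\sum_{k=0}^2\omega_k=0,\qquad\sum_{k=0}^2\omega_kp_k=0 .
\end{equation}
We polarize all three waves in the plane of $n_1,n_2$. Let $b_1=n_1$, and let $b_0,b_2$ be the rotations of $n_0,n_2$ by $\pi/2$ about $n_1\times n_2$. The symbol of the interaction is
\[
\mca(n_1,n_2)=N_3(x)(b_0\otimes n_0,\ b_1\otimes n_1,\ b_2\otimes n_2).
\]
It is real analytic on the connected manifold $\{n_1\ne\pm n_2\}$. Let $\psi$ be the angle between $n_0$ and $n_2$. For isotropic $\mce_3$ the next formula is the symbol of P $+$ SH $\to$ SH computed in \cite[Section 4.3]{DUW}.

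\begin{lemma}\label{lmsymbol}
There is a number $\kappa$, depending on $x$ but not on $n_1,n_2$, such that
\begin{equation}\label{eqavg}
\int_{SO(3)}\mca(\mathcal Rn_1,\mathcal Rn_2)\,d\mathcal R=(\la+\mu)\cos^2\psi+\kappa\cos2\psi .
\end{equation}
Hence $\mca\ne0$ on an open dense set. Given $c_P$ and $c_S$, the restriction of $\rho^{-3/2}\mca$ to any non-empty open set determines $\rho$.
\end{lemma}

\begin{proof}
The cubic part of $W$ is $\mce_3(\sym H)+\frac12\sigma(H):H^TH$. Let $e_k=\sym(b_k\otimes n_k)$, and let $D$ be the third derivative of $\mce_3$. Summing over cyclic permutations $(i,j,k)$ of $(0,1,2)$, we have
\[
\mca=D(e_0,e_1,e_2)+\sum(b_j\cdot b_k)\,n_j\cdot\sigma(e_i)n_k .
\]
In the plane, write $n_1=(1,0)$, $n_k=(\cos\theta_k,\sin\theta_k)$ and $b_k=(-\sin\theta_k,\cos\theta_k)$ for $k=0,2$. The term $i=1$ of the sum is $\cos\psi\,(\la\cos\psi+2\mu\cos\theta_0\cos\theta_2)$. The other two add up to $\mu(2\sin\theta_0\sin\theta_2\cos\psi-\sin^2\psi)$. The total is
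\[
(\la+2\mu)\cos^2\psi-\mu\sin^2\psi=(\la+\mu)\cos^2\psi+\mu\cos2\psi .
\]
Averaging leaves this unchanged and replaces $\mce_3$ by an invariant cubic, which has the form \eqref{eqfive}. The matrices $e_0,e_2$ are traceless and act in the plane, so $e_0e_2+e_2e_0$ is $\tr(e_0e_2)$ times the projection onto the plane. The averaged $D(e_0,e_1,e_2)$ is thus a fixed multiple of $\tr(e_0e_2)=\frac12\cos2\psi$. This proves \eqref{eqavg}.

We have $\psi<\pi$, and $\psi\to\pi$ as $n_1\to n_2$. So $\psi$ ranges over an interval, on which $\cos^2\psi$ and $\cos2\psi$ are linearly independent. Since $\la+\mu>0$, the analytic function $\mca$ is not identically zero. By analytic continuation and \eqref{eqavg}, $\rho^{-3/2}\mca$ on an open set determines $\rho^{-3/2}(\la+\mu)=\rho^{-1/2}(c_P^2-c_S^2)$.
\end{proof}

\subsection{Construction of sources}\label{sec-source}
We use the parameter $q=(x,n_1,n_2)$ and write $c_1=c_P$, $c_0=c_2=c_S$. When $n_1,n_2\to n_*$ we have $n_0\to-n_*$. We can therefore fix $q_*=(0,n_1,n_2)$ with $n_1\ne n_2$ so close to $n_*$ that
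\begin{equation}\label{eqbase}
n_1\cdot n_*>0,\quad n_2\cdot n_*>0,\quad n_0\cdot n_*<0,\quad(c_Pn_1-c_Sn_2)\cdot n_*>0,\quad c_P\,n_1\cdot n_2>c_S .
\end{equation}
For $q$ near $q_*$, let $\varphi_k(y)$ solve $c_k|\nabla\varphi_k|=1$, with $\nabla\varphi_k(x)=p_k$ and with $\varphi_k=K|y-x|^2/(2\omega_k)$ on the plane through $x$ orthogonal to $p_k$. By \eqref{eqres}, $\Phi=\sum\omega_k\varphi_k$ and its gradient vanish at $x$. The eikonal equation gives $(\nabla^2\varphi_k)p_k=\frac12\nabla c_k^{-2}$ at $x$, and so
\[
\nabla^2\Phi(x)=K\sum_{k=0}^2(\id-n_k\otimes n_k)+O(1),\qquad K\to\infty .
\]
Fix $K$ so large that this is positive definite for $q$ near $q_*$.

By \eqref{eqbase}, $\nabla\varphi_k$ is transversal to $\Sigma$ near $0$. Let $\wt\varphi_k$ solve $\wt c_k|\nabla\wt\varphi_k|=1$ with the same value and gradient as $\varphi_k$ on $\Sigma$. All six phases are defined on a fixed neighborhood of $0$ and are smooth in $q$. In this neighborhood $\wt\varphi_k=\varphi_k$ on $V_-$. Let $\gamma_k$ be the ray of $\varphi_k$ with $\gamma_k(0)=x$. Let $\wt\gamma_k$ be the ray of $\wt\varphi_k$ that crosses $\Sigma$ at the same time and place. The two coincide while they are in $\overline{V_-}$.

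Fix a small $\delta>0$, and then restrict $q$ to a small connected product neighborhood of $q_*$. We can arrange that on $[-\delta,\delta]$ each ray crosses $\Sigma$ exactly once, at a time in $(-\delta/4,\delta/4)$, and that
\begin{equation}\label{eqonce}
(\gamma_1'-\gamma_2')\cdot n_*>0,\qquad(\wt\gamma_1'-\wt\gamma_2')\cdot n_*>0 .
\end{equation}
The rays $\gamma_1,\gamma_2$ lie in $V_-$ for $t\le-\delta/4$, and $\gamma_0$ does so for $t\ge\delta/4$.

Let $x\in V_+$. Apply Lemma \ref{lmpacket} with $\varphi_k$, $\omega_k$, a profile $\chi\ge0$ with $\chi(0)=1$, and amplitudes $a_k$ with $a_k(x)=b_k$. We use the forward version for $k=1,2$ and the backward version for $k=0$. The sources $F_k$ are admissible. In the second body the same sources generate packets along $\wt\gamma_k$, with phases $\wt\varphi_k$ and amplitudes $\wt a_k$ equal to $a_k$ in $V_-$.

By \eqref{eqonce}, $\gamma_1(t)=\gamma_2(t)$ only at $t=0$. For thin tubes and small $\supp\chi$, the packets of the first body thus overlap only near $(0,x)$, where $x$ is the only critical point of $\Phi$. By \eqref{eqres} the product of their oscillating factors is $e^{-i\tau\Phi}$. Stationary phase in the three space variables gives
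\begin{equation}\label{eqstat}
\int_\R\int_{V_+}N_3(\nabla v_0,\nabla v_1,\nabla v_2)\,dydt=\tau^{3/2}\big(C_q\,\mca(n_1,n_2)+O(\tau^{-1})\big).
\end{equation}
Here $C_q\ne0$ depends only on the phases, the $\omega_k$ and $\int\chi^3dt$.

\subsection{The wave speeds and the density}\label{sec-speed}
By \eqref{eqonce} and the implicit function theorem, after shrinking the neighborhood of $q_*$ there is a unique $\wt t(q)\in[-\delta,\delta]$ at which $(\wt\gamma_1-\wt\gamma_2)\cdot n_*=0$, and it is smooth in $q$. We claim that
\begin{equation}\label{eqmeet}
\wt\gamma_1(\wt t)=\wt\gamma_2(\wt t)=:\wt x(q).
\end{equation}
If $x\in\overline{V_-}$, this holds with $\wt t=0$ and $\wt x=x$. Let $x\in V_+$ and $\mca(n_1,n_2)\ne0$. If \eqref{eqmeet} failed, thin packets along $\wt\gamma_1$ and $\wt\gamma_2$ would have disjoint supports for $|t|\le\delta$. The right side of \eqref{eqid} would be $O(1)$, contrary to \eqref{eqstat}. By Lemma \ref{lmsymbol} and continuity, \eqref{eqmeet} holds for all $q$.

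A ray $y(t)$ and its slowness $p(t)=\nabla\varphi(y(t))$ solve Hamilton's equations for $\frac12c^2|p|^2$, with $c|p|=1$. For a smooth family of such solutions, these equations show that $p\cdot y'=1$ and that $p\cdot\p_qy$ does not depend on $t$. For $k=1,2$ the families $\gamma_k$ and $\wt\gamma_k$ coincide near $t=-\delta/2$, so this conserved quantity is the same for both. Let $\wt p_k$ be the slowness of $\wt\gamma_k$ at time $\wt t$. Differentiating \eqref{eqmeet}, we obtain an identity between one-forms in $q$:
\begin{equation}\label{eqform}
\wt p_k\cdot d\wt x-d\wt t=p_k\cdot dx,\qquad k=1,2 .
\end{equation}

Vary only $n_2$. Then $\wt\gamma_1$ is fixed, so $d\wt x=\wt c_P^{\,2}\wt p_1d\wt t$. The case $k=2$ of \eqref{eqform} becomes
\[
(\wt c_P^{\,2}\,\wt p_1\cdot\wt p_2-1)\,d\wt t=0 .
\]
At $q_*$ the factor is $(c_P/c_S)n_1\cdot n_2-1>0$. Hence $d\wt t=0$ and $d\wt x=0$ near $q_*$. Varying only $n_1$ gives the same conclusion, the factor at $q_*$ being $(c_S/c_P)n_1\cdot n_2-1<0$. Therefore $\wt x=\Psi(x)$ and $\wt t=\theta(x)$ depend only on $x$, in a ball around $0$. Since $\Psi$ is the identity on $V_-$, we have $D\Psi(0)=\id$, and we may assume that $D\Psi$ is invertible.

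Now \eqref{eqform} reads $(D\Psi)^T\wt p_k=p_k+\nabla\theta$. For $k=1,2$ the quadratic polynomial
\[
p\mapsto\big|(D\Psi)^{-T}(p+\nabla\theta)\big|^2-\wt c_k(\Psi(x))^{-2}
\]
thus vanishes on an open piece of the sphere $|p|=1/c_k(x)$. It must be a constant multiple of $|p|^2-c_k(x)^{-2}$. The quadratic and linear terms show that $\Psi$ is conformal and $\nabla\theta=0$. By Liouville's theorem, a smooth conformal map on a connected open subset of $\R^3$ is a M\"obius transformation. As $\Psi$ is the identity on an open set, it is the identity. The constant terms now give
\[
\wt c_P=c_P,\qquad\wt c_S=c_S\qquad\text{near }0 .
\]

Decrease $\delta$ and the neighborhood of $q_*$ so that the rays stay where the speeds agree. Then $\wt\varphi_k=\varphi_k$ near the rays, and \eqref{eqtrans} gives $\wt a_k=(\rho/\wt\rho)^{1/2}a_k$. Applying \eqref{eqstat} to both sides of \eqref{eqid}, we find $\rho^{-3/2}\mca=\wt\rho^{\,-3/2}\wt\mca$ for an open set of $(n_1,n_2)$. Lemma \ref{lmsymbol} gives $\rho(x)=\wt\rho(x)$. So the bodies agree to order $2$ near $0$.

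\subsection{The self-interaction of a packet}\label{sec-self}
Let $m\ge2$ be arbitrary. Near $0$ we now have $P=\wt P$, and the bodies agree to order $m$ in $V_+$. There
\[
(N_{m+1}-\wt N_{m+1})(H_0,\dots,H_m)=D(\sym H_0,\dots,\sym H_m),
\]
where $D$ is now the $(m+1)$-th derivative of $\mce_{m+1}-\wt\mce_{m+1}$. Choose a small ball $V'$ around $0$ and then a small $\delta$. Sources in $(-\delta,\delta)\times(V_-\cap V')$ are admissible, and by finite speed of propagation their waves in the two bodies coincide for $|t|\le\delta$. For such sources \eqref{eqid} becomes
\begin{equation}\label{eqD}
\int_{-\delta}^\delta\int_{V_+}D(\sym\nabla v_0,\dots,\sym\nabla v_m)\,dydt=0 .
\end{equation}

Let $x\in V_+$ be close to $0$, let $n$ be a unit vector close to $n_*$, and let $c$ be either speed. Solve $c|\nabla\varphi|=1$ with $\nabla\varphi(x)=n/c(x)$ and $\varphi=0$ on the plane through $x$ orthogonal to $n$. As before, the ray $\gamma$ with $\gamma(0)=x$ stays in $V'$ for $|t|\le\delta$ and crosses $\Sigma$ once, transversally, at a time $t_*\in(-\delta/4,0)$. We also take $x$ so close to $0$ that its $g_S$-distance to $V_-$ within $V'$ is less than $\delta/4$.

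Let $a$ be a real solution of \eqref{eqtrans}, and let $\eta$ be a real cutoff that is constant on rays. Take for $v_1$ the packet with amplitude $\eta a$, a real profile $\chi$ and $\omega=1$. Put $v_2=\overline{v_1}$, and keep $v_0,v_3,\dots,v_m$ fixed. The oscillations cancel. Dividing \eqref{eqD} by $\tau^2$ and letting $\tau\to\infty$ gives
\[
\int_{-\delta}^\delta\int_{V_+}\chi(t-\varphi)^2\eta^2\,D(\sym\nabla v_0,\alpha,\alpha,\sym\nabla v_3,\dots,\sym\nabla v_m)\,dydt=0,
\]
where $\alpha=\sym(a\otimes\nabla\varphi)$. Let $\chi^2\eta^2$ tend to the delta function in $t-\varphi$ and the two coordinates that label the rays. We get
\begin{equation}\label{eqray}
\langle G,v_0\rangle=0,\qquad\text{where}\quad\langle G,\phi\rangle=\int_{t_*}^\delta Z(t):\nabla\phi(t,\gamma(t))\,dt .
\end{equation}
The smooth symmetric matrix $Z(t)$ represents the linear form $D(\cdot,\alpha,\alpha,\sym\nabla v_3,\dots,\sym\nabla v_m)$ at $(t,\gamma(t))$, multiplied by a positive Jacobian.

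So $G$ is a point source that moves along the ray and cannot be seen from $V_-$. We show that $Z(0)=0$. Define the distribution $w$ by $\langle w,F_0\rangle=\langle G,Q^-F_0\rangle$. Then $Pw=G$, and $w=0$ in $(-\delta,\delta)\times(V_-\cap V')$ by \eqref{eqray}. Let $\mathcal C=\gamma([-\delta,\delta])$. In three dimensions a path can be moved off this arc with an arbitrarily small change of length. Hence every $y\notin\mathcal C$ close to $x$ is joined to $V_-$ in $V'\setminus\mathcal C$ by a path of length less than $\delta/2$. By Lemma \ref{lmucp}, $w$ is supported in $\R\times\mathcal C$ near $(0,x)$.

Choose local coordinates $(s,y')\in\R\times\R^2$ with $\mathcal C=\{y'=0\}$. If $w$ is not zero in a small neighborhood of $(0,x)$, then there
\[
w=\sum_{|j|\le k}w_j(t,s)\otimes\p^j\delta_0(y'),
\]
with $k\ge0$ and $w_j\neq0$ for some $|j|=k$. The terms of order $k+2$ in the corresponding expansion of $Pw$ are obtained by multiplying the polynomial $\sum_{|j|=k}w_j\xi^j$ by the matrix $-(\la+\mu)\xi\otimes\xi-\mu|\xi|^2\id$, where $\xi$ is conormal to $\mathcal C$. This matrix is invertible for real $\xi\ne0$, so these terms do not all vanish. But $G$ contains at most one derivative of $\delta_0(y')$. Hence $w=0$ near $(0,x)$. Then $G=0$ there, and $Z(0)=0$.

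If $m\ge3$, we next vary $v_3,\dots,v_m$. A P packet through $(0,x)$ with direction $n'$ has $\sym\nabla v(0,x)$ proportional to $n'\otimes n'+O(\tau^{-1})$. The matrices $n'\otimes n'$, with $n'$ near $n_*$, span all symmetric matrices, and so do these values for large $\tau$. It follows that for all symmetric $e_0,e_3,\dots,e_m$ the quadratic form
\[
\mathfrak d(\alpha)=D(x)(e_0,\alpha,\alpha,e_3,\dots,e_m)
\]
vanishes at $n\otimes n$ and at $\sym(b\otimes n)$, $b\perp n$. We have shown this for $n$ near $n_*$. By analyticity on $SO(3)$ it holds for every $n$.

Let $E_1,E_2,E_3$ be the projections onto the axes of an orthonormal basis. Then $\mathfrak d(E_i)=0$. Also $\mathfrak d(E_i-E_j)=0$, because $E_i-E_j$ has the form $\sym(b\otimes n)$ with $b\perp n$. So $\mathfrak d$ vanishes on the span of the $E_i$, and $\mathfrak d=0$ by the spectral theorem. Thus $D(x)=0$, and Proposition \ref{proploc} is proved.\qed

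\section{Continuation of the nonlinear responses}\label{sec-cont}
To use Proposition \ref{proploc} away from $\Gamma$, we move sources and receivers through the region where the bodies agree. The approximating waves of Lemma \ref{lmrunge} are not controlled inside $U_1$. We deal with this by switching off the nonlinearity there.

\begin{lemma}\label{lmstep}
Let $m\ge1$, and let $Y,Y'\subset U\subset\Omega\cap\wt\Omega$ be open. Suppose that the bodies agree to order $m+1$ in $U$, are $(m-1)$-equivalent on $(U,\ell)$, and are $m$-equivalent on $(Y,\ell)$. If each point of $Y'$ is joined to $Y$ by a path in $U$ of length less than $a$, then they are $m$-equivalent on $(Y',\ell-2a)$.
\end{lemma}

\begin{proof}
Let $m=1$. For $G$ supported in $(0,\infty)\times Y$, the difference $Q^+G-\wt Q^+G$ solves the homogeneous equation in $\R\times U$ and vanishes in $(-\infty,\ell)\times Y$. By Lemma \ref{lmucp} it vanishes in $(-\infty,\ell-a)\times Y'$. By \eqref{eqrec} and time reversal, $Q^+F=\wt Q^+F$ in $(-\infty,\ell-a)\times Y$ for $F$ supported in $(0,\infty)\times Y'$. A second use of Lemma \ref{lmucp} gives the claim.

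Let $m\ge2$ and $F,F_0\in C_0^\infty((a,\ell-a)\times Y')$. It suffices to prove
\begin{equation}\label{eqgoal}
\langle Q^{(m)}(F)-\wt Q^{(m)}(F),F_0\rangle=0 .
\end{equation}
By compactness there is an open $U_1\Subset U$ in which all points of the spatial supports of $F,F_0$ are joined to $Y\cap U_1$ by paths of length less than $a$. Take $\chi\in C_0^\infty(U)$ equal to $1$ near $\overline{U_1}$. Define $Q_\chi^{(k)}$ like $Q^{(k)}$, with $(1-\chi)R$ in place of $R$. We claim that for $G\in C_0^\infty((0,\infty)\times U)$ and $k\le m$,
\begin{equation}\label{eqcut}
Q_\chi^{(k)}(G)-\wt Q_\chi^{(k)}(G)=Q^{(k)}(G)-\wt Q^{(k)}(G)\quad\text{in }(0,\ell)\times U .
\end{equation}

This is clear for $k=1$. Assume it for all orders below $k$, where both sides are then zero by hypothesis. The series $v=\sum\eps^jQ^{(j)}_\chi(G)$ is the formal solution of the original equation with source
\[
\eps G-\nabla\cdot\big(\chi R(x,\nabla v)\big).
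\]
This source is supported in $U$. Modulo $\eps^{k+1}$ it involves only coefficients of $v$ of order below $k$, so for $t<\ell$ it is the same for both bodies. Now $Q_\chi^{(k)}(G)$ is the sum of $Q^{(k)}(G)$ and of polarizations of $Q^{(j)}$, $j<k$, evaluated on coefficients of this source. The latter terms are the same for both bodies in $(0,\ell)\times U$, by $(m-1)$-equivalence. This proves \eqref{eqcut}.

For $G_0\in C_0^\infty((-\infty,\ell)\times U)$ we have, as in \eqref{eqgreen},
\begin{equation}\label{eqcont}
\langle Q_\chi^{(m)}(G),G_0\rangle=-\int_0^\ell\int_\Omega(1-\chi)R_m:\nabla Q^-G_0\,dxdt .
\end{equation}
For $j\ge2$ the $j$-th coefficient of $v$ is $Q^+\nabla\cdot((1-\chi)R_j)$. Hence \eqref{eqcont} depends only on the restrictions of $Q^+G$ and $Q^-G_0$ to $[0,\ell]\times(\overline\Omega\setminus\overline{U_1})$, and it is continuous in the $C^\infty$ topology. The same is true in the second body. By \eqref{eqcut} the two expressions are equal if $G,G_0$ have spatial supports in $Y\cap U_1$. Lemma \ref{lmrunge} and its image under $t\mapsto\ell-t$ show that they are equal for $G=F$, $G_0=F_0$. Using \eqref{eqcut} once more gives \eqref{eqgoal}.
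\end{proof}

The lemma needs the lower order responses on all of $U$ and for the full time $\ell$. Applying it once to a long path would therefore lose time. Short steps avoid this loss.

\begin{prop}\label{proppath}
Let $m\geq1$, and let the bodies agree to order $m+1$ near a path $\gamma:[0,L]\to\Omega\cap\wt\Omega$ parametrized by length. Suppose that they are $m$-equivalent on $(Y,T)$ for a neighborhood $Y$ of $\gamma(0)$. For every $\ell<T-2L$ they are $m$-equivalent on $(Y',\ell)$ for some neighborhood $Y'$ of $\gamma(L)$.
\end{prop}

\begin{proof}
We argue by induction on $m$. Fix $\eta>0$. Each $\gamma(s)$ has a neighborhood $U_s$ in which the bodies agree to order $m+1$ and such that they are $(m-1)$-equivalent on $(U_s,T-2s-\eta)$. For $m=1$ the last condition is empty, and otherwise it is the induction hypothesis. By compactness there is a partition $0=s_0<\dots<s_J=L$ such that each $\gamma([s_j,s_{j+1}])$ lies in some $U_s$ with $|s-s_j|<\eta/2$. Put
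\[
\ell_j=T-2s_j-2\eta-j\eta/J .
\]
The bodies are $(m-1)$-equivalent on $(U_s,\ell_j)$ for this $s$. Suppose that they are $m$-equivalent for time $\ell_j$ near $\gamma(s_j)$, as they are for $j=0$. Lemma \ref{lmstep} with $U=U_s$ and $a=s_{j+1}-s_j+\eta/(2J)$ gives the same for time $\ell_{j+1}$ near $\gamma(s_{j+1})$. We end with $\ell_J=T-2L-3\eta$, and $\eta$ is arbitrary.
\end{proof}

\section{The inverse problem}\label{sec-inv}

\begin{proof}[Proof of Theorem \ref{main2}]
We use induction on $m$. Thus for $m\ge3$ we may assume that $\Omega_T=\wt\Omega_T$ and that the bodies agree to order $m$ there. Fix $x_1\in\Omega_T$ and a path of length less than $T/2$ from a point $z\in\Gamma$ to $x_1$. Apart from $z$, it lies in $\Omega_T$.

{\em Step 1: agreement near $z$.} By Lemma \ref{lmbdy}, we can apply Lemma \ref{lmext} with $m=1$. Let $V$ be a small ball around $z$ in the enlarged domains, with $V_+=V\cap\Omega$ and $V_-=V\cap E$. Take sources in $\R\times V_-$ supported close to $(0,z)$. By $1$-equivalence and time reversal, $v_k$ and $\wt v_k$ have the same trace on $\Gamma$ for small $|t|$. We use these traces as boundary data in the first identity of \eqref{eqgreen}, after a time translation. By finite speed of propagation the integrands are supported in $V$.

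If $m=2$, the term $R'_m$ in \eqref{eqRm} is absent. If $m\ge3$, the formal solutions of the two bodies coincide up to order $m-1$ for these times, because they are supported where the bodies agree to order $m$. The backward waves coincide as well, so the terms with $R_m'$ cancel. In both cases $\La^{(m)}=\wt\La^{(m)}$ and polarization give \eqref{eqid}. By Proposition \ref{proploc}, the bodies agree to order $m+1$ in $\Omega$ near $z$.

{\em Step 2: a moving ball.} We can now apply Lemma \ref{lmext} with the given $m$ and a smaller cap $E$. Prolong the path slightly into $E$. This gives a path $\gamma:[0,L]\to\Omega^e$, parametrized by length, with $\gamma(0)\in E$, $\gamma(L)=x_1$ and $2L<T$. Let $\mcb_s$ be the open Euclidean ball of radius $r$ around $\gamma(s)$, and put $a=2r/\min c_S$. Choose $r$ so small that
\[
\mcb_0\subset E,\qquad\overline{\mcb_s}\subset\Omega^e\ \text{ for all }s,\qquad 2ma<T-2L .
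\]
If $m\ge3$, we also require that the bodies agree to order $m$ near every $\overline{\mcb_s}$.

Let $I$ be the set of $s\in[0,L]$ such that, for all $s'\le s$, the ball $\mcb_{s'}$ lies in $\wt\Omega^e$ and the bodies agree to order $m+1$ in it. Then $0\in I$, and $I$ is closed because the balls are open. Let $s\in I$ and $\mcb=\mcb_s$. We show that the agreement extends to a neighborhood of $\overline\mcb$, so that $I$ is also open.

Fix $\ell$ with $2ma<\ell<T-2L$. By Proposition \ref{proppath}, the bodies are $m$-equivalent on $(Y,\ell)$ for a neighborhood $Y\subset\mcb$ of the center. Apply Lemma \ref{lmstep} with $U=Y'=\mcb$ for the orders $k=1,\dots,m$ in turn. It shows that the bodies are $k$-equivalent on $(\mcb,\ell-2ka)$. In particular they are $m$-equivalent on $\mcb$ for a positive time.

Let $x_0\in\p\mcb$. We first check that $x_0\in\wt\Omega^e$. Apply Lemma \ref{lmpacket} in the first body to a short ray that leaves $\mcb$ normally at $x_0$. It gives a source $F$ in $\mcb$ with $Q^+F(0,x_0)\ne0$. By $1$-equivalence, $Q^+F(0,\cdot)=\wt Q^+F(0,\cdot)$ in $\mcb$. The latter vanishes on $\p\wt\Omega^e$, so $x_0\notin\p\wt\Omega^e$.

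Now take a small ball $V$ around $x_0$, with $V_-=V\cap\mcb$. For sources in $\R\times V_-$ close to $(0,x_0)$, use $m$-equivalence in the second identity of \eqref{eqgreen}. As in Step 1, the integrands are supported in $V$ and the terms with $R_m'$ cancel. The contributions of $V_-$ cancel too, since the linear waves and the forms $N_{m+1}$ agree in $\mcb$. We obtain \eqref{eqid}, and Proposition \ref{proploc} gives agreement to order $m+1$ near $x_0$. Hence $I=[0,L]$.

{\em Step 3: conclusion.} Apart from $z$, the original path lies in $\wt\Omega$, and the bodies agree to order $m+1$ along it. It has the same length in both bodies, so $x_1\in\wt\Omega_T$. Thus $\Omega_T\subset\wt\Omega_T$, with agreement to order $m+1$ on $\Omega_T$. Exchanging the bodies gives $\Omega_T=\wt\Omega_T$.

Finally, suppose that $2\sup d_S<T'<T$. What we have proved, applied to $T'$ and $T$, gives $\wt\Omega_{T'}=\Omega=\wt\Omega_T$. The continuous function $2\wt d_S(\cdot,\Gamma)$ therefore omits the values in $[T',T)$. As $\wt\Omega$ is connected, $\wt\Omega=\wt\Omega_{T'}=\Omega$.
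\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Theorem \ref{main2} with $m=2$ determines $\rho,\mce_2,\mce_3$ on $\Omega_T$, and on its closure by continuity. The invariants in \eqref{eqenergy} and \eqref{eqfive} are linearly independent, so their coefficients $\la,\mu,A,B,C$ are determined.
\end{proof}

\begin{remark}\label{rmsharp}
Suppose that two bodies with the same domain differ only on a compact subset $K$ of $\{2d_P(\cdot,\Gamma)>T\}$. The function $d=\min(d_P(\cdot,\Gamma),T/2)$ is $1$-Lipschitz for both $g_P$ and $\wt g_P$. By finite speed of propagation, all coefficients of both formal solutions vanish for $t<d(x)$, and so for $t<T/2$ near $K$. Induction in \eqref{eqhier} then shows that they coincide for $t+d(x)<T$. Hence $\La^{(k)}=\wt\La^{(k)}$ for every $k$.

Now let $0<\theta<2$. Take a large ball with constant parameters such that $1<c_P/c_S<2/\theta$, which \eqref{eqassum} allows. The open set $\{2d_P>T\}\cap\{\theta d_S<T\}$ is not empty, and a change of the parameters supported in it affects no $\La^{(k)}$. So Theorem \ref{main2} fails if $\Omega_T$ is replaced by $\{\theta d_S<T\}$.
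\end{remark}

\end{document}
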